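# Nearly perfect matchings in regular hypergraphs beyond the nibble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every $k$-uniform $D$-regular simple hypergraph on $N$ vertices has a matching which misses at most $ND^{-\min\{1,\,2/(k-2)\}+o(1)}$ vertices. For $k=3$ and $k=4$ this exponent is best possible. For every $k\ge4$ it is more than twice the previous best exponent, due to Kang, Kühn, Methuku and Osthus. No relation between $N$ and $D$ is needed. A version for fractional matchings and higher codegrees also strengthens the matching bound of Gould and Kelly. For $k\ge5$ the optimal exponent remains open, and we relate it to a problem on locally correctable codes.

## 1. Introduction

### 1.1. Background

The *codegree* of a hypergraph is the largest number of edges containing two given vertices. A hypergraph is *simple* if its codegree is at most 1. Building on Rödl's nibble [18], Frankl and Rödl [5] and Pippenger (see [17]) showed that a regular hypergraph of small codegree has a matching covering almost all vertices. We study how few vertices need to be left uncovered.

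**Theorem 1.1** (Alon, Kim and Spencer [1]). *Every $k$-uniform $D$-regular simple hypergraph on $N$ vertices has a matching which misses $O(ND^{-1/(k-1)})$ vertices if $k>3$, and $O(ND^{-1/2}\log^{3/2}D)$ vertices if $k=3$.*

Kostochka and Rödl [12] and Vu [19] allowed codegree $C$, with $D/C$ in place of $D$, up to lower order factors. Alon, Kim and Spencer asked whether their bound is tight. For $k>3$ it is not, as was shown by augmenting the output of the nibble.

**Theorem 1.2** (Kang, Kühn, Methuku and Osthus [8]). *Let $k>3$, $0<\gamma,\mu<1$ and $0<\eta<\frac{k-3}{(k-1)(k^3-2k^2-k+4)}$. Let $N$ be large and $D\ge\exp(\log^\mu N)$. Then every $k$-uniform $D$-regular hypergraph on $N$ vertices with codegree at most $C\le D^{1-\gamma}$ has a matching which misses at most $N(D/C)^{-1/(k-1)-\eta}$ vertices.*

More recently, Gould and Kelly [6] made use of all higher codegrees. Suppose that all degrees are $(1\pm\varepsilon)D$ and that every $i$ vertices lie in at most $D_i$ edges. They obtain a matching which misses $NB^{-1+o(1)}\log^{O(1)}D$ vertices, where
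$$B=\min\Big\{(D/D_2)^{1/2},\ \min_{4\le i\le k}(D/D_i)^{1/(i-1)},\ 1/\varepsilon\Big\}.\tag{1.1}$$
Lee [14] showed that a uniformly random matching of a regular simple hypergraph of polynomial degree typically misses about $ND^{-1/k}$ vertices. For largest matchings in simple hypergraphs, Theorem 1.1 (for $k=3$) and Theorem 1.2 are to our knowledge still the best bounds.

For a lower bound, take disjoint copies of a Steiner system $S(2,k,n)$ with $n\equiv1\pmod{k(k-1)}$. These exist for large $n$ by Wilson's theorem [20]. Every matching misses a vertex in each copy, so it misses at least $N/(kD)$ vertices.

### 1.2. New results

**Theorem 1.3.** *For all $k\ge3$ and $\gamma>0$ there is $D_0$ such that the following holds. Let $H$ be a $k$-uniform $D$-regular multi-hypergraph on $N$ vertices with codegree at most $C\le D/D_0$. Then $H$ has a matching which misses at most*
$$N(D/C)^{-\min\{1,\,2/(k-2)\}+\gamma}$$
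*vertices.*

For $k=3$ and $k=4$ the exponent thus rises from $1/2$ and $11/32$ to the optimal value $1$. We do not obtain the exponent $1$ for $k\ge5$. Section 8 describes an obstacle.

Theorem 1.3 follows from a more general result. For a nonnegative weighting $x$ of the edges and a vertex set $S$, put $d_x(S)=\sum_{e\supseteq S}x_e$. Then $x$ is a *fractional matching* if $d_x(v)\le1$ for all vertices $v$, and it is *perfect* if equality always holds. For an integer $1\le h<k$, put
$$\kappa=\max\{h,(k-2)/2\}.$$
We call $x$ *$(h,\delta)$-sparse* if $d_x(S)\le\delta^{|S|-1}$ whenever $2\le|S|\le h$, and $d_x(S)\le\delta^\kappa$ whenever $|S|=h+1$.

**Theorem 1.4.** *For all $k\ge3$, $1\le h<k$ and $0<\gamma<1$ there is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. Let $H$ be a $k$-uniform hypergraph on $N$ vertices with an $(h,\delta)$-sparse fractional matching $x$. Then $H$ has a matching which covers at least $k\sum_ex_e-\delta^{1-\gamma}N$ vertices.*

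This applies to almost regular hypergraphs: degrees $(1\pm\varepsilon)D$ cost at most $2\varepsilon N$ further vertices. The case $h=k-1$ implies the bound of Gould and Kelly on the size of the matching. The case $h=\lceil k/2\rceil-1$ improves (1.1) to
$$B=\min\Big\{\min_{2\le i\le\lceil k/2\rceil}(D/D_i)^{1/(i-1)},\ 1/\varepsilon\Big\}.$$

### 1.3. Corollaries

#### 1.3.1. Matchings in Steiner systems

**Corollary 1.5.** *For fixed $2\le t<k$, every Steiner system $S(t,k,n)$ has a matching which misses at most $n^{1-\min\{1,\,2(t-1)/(k-2)\}+o(1)}$ points. In particular, only $n^{o(1)}$ points are missed if $k\le2t$.*

For $k\ge4$ this improves the bounds given by [6] and [8], which are never below $n^{1/2}$. For Steiner triple systems, sharper results are known [9, 16].

#### 1.3.2. Partial edge-colourings

**Corollary 1.6.** *Let $H$ be as in Theorem 1.3, with $D_0$ large enough. Then all but a $(D/C)^{-\min\{1,\,2/(k-1)\}+\gamma}$ proportion of the edges of $H$ can be properly coloured with $D$ colours.*

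For example, every Latin square of order $n$ has $n$ disjoint partial transversals which together miss only $n^{1+o(1)}$ cells.

### 1.4. Organisation of the paper

Sections 2 and 3 contain notation and tools, and Section 4 sketches the argument. Sections 5 and 6 prove Theorem 1.4 for perfect fractional matchings. Section 7 deduces the results above, and Section 8 concerns codes.

## 2. Notation

We identify subsets of $V=V(H)$ with their indicator vectors. We write $\oplus$ for symmetric difference, $\mathbf 1$ for the all-ones vector and $u_+$ for $\max\{u,0\}$. For $\phi\in\mathbb R^V$ we put $\phi(e)=\sum_{v\in e}\phi_v$. For an edge weighting $y$, we write $d_y$ for the vector $(d_y(v))_{v\in V}$. The law of a set containing each vertex independently with probability $\theta$ is denoted by $\nu_\theta$.

Throughout Sections 3–6, $x$ is an $(h,\delta)$-sparse **perfect** fractional matching of $H$. We choose constants from right to left so that
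$$0<\delta\ll\alpha\ll1/m\ll\varepsilon\ll\gamma,1/k,\qquad\text{and put}\qquad\eta=\delta^{1-\gamma}.$$
Here $m$ is an integer. Implicit constants may depend on $k,\gamma,\varepsilon,m,\alpha$, but never on $\delta$ or $H$. All pairs satisfy $d_x(uv)\le\delta$, and hence $\delta N\ge1$.

## 3. Preliminaries

### 3.1. Probabilistic tools

For $a\ge0$ and $b>0$, put $\Phi(a,b)=a\log(a/b)-a+b$. It is elementary that
$$(\sqrt a-\sqrt b)^2\le\Phi(a,b)\le9\log(\mathrm e+a/b)\,(\sqrt a-\sqrt b)^2.\tag{3.1}$$
We write $\mathrm{KL}$ for relative entropy. We use the chain rule, data processing, Pinsker's inequality and the entropy inequality
$$\mathbb E_\mu Y\le\mathrm{KL}(\mu\|\nu)+\log\mathbb E_\nu\mathrm e^Y.$$
We also need Finner's inequality [4]. It states that if $y$ is a fractional matching, $\nu$ is a product measure with coordinates indexed by $V$, and each $f_e\ge0$ depends only on the coordinates in $e$, then
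$$\mathbb E_\nu\prod_ef_e^{y_e}\le\prod_e(\mathbb E_\nu f_e)^{y_e}.$$

**Lemma 3.1.** *Let $\nu$ be a product measure on $\{0,1\}^V$ with means $\theta_v$, and let $K=\mathrm{KL}(\mu\|\nu)$. Let $Y_v$, $v\in V$, be functions of $\sigma\in\{0,1\}^V$. Suppose that flipping $\sigma_u$ changes $Y_v$ by at most $c_{uv}$, where $(c_{uv})$ has entries $O(\delta)$ and row and column sums $O(1)$. Then*
$$\sum_v\mathbb E_\mu(Y_v-\mathbb E_\nu Y_v)^2=O(K+\delta N).$$
*Moreover, if $V$ is ordered and each $Y_v$ depends only on the coordinates before $v$, then*
$$\Big|\sum_v\mathbb E_\mu\big[(\sigma_v-\theta_v)(Y_v-1)\big]\Big|\le K+\sum_v\mathbb E_\mu(Y_v-1)^2.$$

*Proof.* Fix an order on $V$. Let $m_u$ be the conditional expectation of $\sigma_u-\theta_u$ under $\mu$, given the earlier coordinates. The chain rule and Pinsker's inequality give $\sum_u\mathbb E_\mu m_u^2\le K$. This proves the second assertion.

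The Doob martingale under $\nu$ gives $Y_v-\mathbb E_\nu Y_v=\sum_u(\sigma_u-\theta_u)Y_{uv}$, where $|Y_{uv}|\le c_{uv}$ and $Y_{uv}$ depends only on coordinates before $u$. Under $\mu$, the sum $\sum_u(\sigma_u-\theta_u-m_u)Y_{uv}$ is a martingale with second moment at most $\sum_uc_{uv}^2=O(\delta)$. The square of the remaining part is $O(\sum_uc_{uv}m_u^2)$ by Cauchy–Schwarz. Now sum over $v$. ∎

**Lemma 3.2.** *Let $\nu$ be a product measure on $\Omega^V$, with $\Omega$ finite, and let $K=\mathrm{KL}(\mu\|\nu)$. Let $w$ be an edge weighting with vertex degrees $O(1)$. For each edge $e$, let $g_e$ be a function of the coordinates in $e$ with $|g_e|=O(1)$ and $\mathbb E_\nu g_e=0$. Let $\mathcal A$ be a finite set of vectors $(a_e)$ with entries $O(1)$. Then for every constant $c>0$,*
$$\mathbb E_\mu\max_{a\in\mathcal A}\Big(\Big|\sum_ew_ea_eg_e\Big|-c\sum_ew_e|a_e|\Big)\le O\big(K+\log(2|\mathcal A|)\big).$$

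*Proof.* Apply Finner's inequality to a constant multiple of $w$. For a small enough constant $\lambda>0$ it gives
$$\log\mathbb E_\nu\exp\Big(\pm\lambda\sum_ew_ea_eg_e\Big)\le O(\lambda^2)\sum_ew_ea_e^2\le\lambda c\sum_ew_e|a_e|.$$
So if $Y$ denotes the maximum, then $\mathbb E_\nu\mathrm e^{\lambda Y}\le2|\mathcal A|$. Now use the entropy inequality. ∎

**Lemma 3.3.** *Consider a finite-state jump process in which jumps of type $i$ occur at bounded predictable rates $r_i(s)$. Let $\mathcal C$ be a finite family of deterministic functions $c=(c_i(s))$ with $|c_i(s)|\le1/\lambda$. Let $\mathcal M_c$ be the sum of $c_i(s)$ over all jumps up to time $t$, minus $\int_0^t\sum_ir_ic_i\,ds$. Then*
$$\mathbb E\max_{c\in\mathcal C}\Big(|\mathcal M_c|-\lambda\int_0^t\sum_ir_ic_i^2\,ds\Big)\le\frac{\log(2|\mathcal C|)}{\lambda}.$$

*Proof.* We have $\mathrm e^u-1-u\le u^2$ for $|u|\le1$. So the exponential martingale shows that $\exp(\pm\lambda\mathcal M_c-\lambda^2\int\sum_ir_ic_i^2)$ has expectation at most 1. Sum over $c$ and both signs, and apply Jensen's inequality. ∎

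### 3.2. Test vectors

Let $A$ be the matrix with zero diagonal and $A_{uv}=d_x(uv)$ for $u\ne v$. It is symmetric, with row sums $k-1$. Put
$$j=\lceil6/\gamma\rceil,\qquad L=2k^j,\qquad\mathcal E(\phi)=\sum_ex_e|\phi(e)|.$$
Clearly $\mathcal E(\phi)\le\|\phi\|_1$. Since $((I+A)\phi)_v=\sum_{e\ni v}x_e\phi(e)$, we have $\|(I+A)\phi\|_1\le k\mathcal E(\phi)$. Telescoping gives
$$\|\phi-(-A)^j\phi\|_1\le k^{j+1}\mathcal E(\phi).\tag{3.2}$$
Let $\Psi^*=\{A^j\phi:\|\phi\|_\infty\le L\}$. Its members have entries $O(1)$.

**Lemma 3.4.** *There are a finite set $\Psi\subseteq\Psi^*$ containing $0$ and a partition of $\{0,1\}^V$ into cells with the following properties.*

1. *Both $2|\Psi|$ and the number of cells are at most $\mathrm e^{\eta N}$.*
2. *Every member of $\Psi^*$ is within $\ell_1$-distance $O(\delta^2N)$ of $\Psi$.*
3. *If $T$ and $T'$ lie in the same cell, then $|\langle\psi,T-T'\rangle|=O(\delta^2N)$ for all $\psi\in\Psi$.*

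*Proof.* Let $\mathcal W$ be spanned by the eigenvectors of $A$ whose eigenvalues exceed $\delta^{\gamma/3}$ in absolute value. As $\operatorname{tr}A^2\le k\delta N$, we have $\dim\mathcal W\le k\delta^{1-2\gamma/3}N$. Split the ball of radius $L\sqrt N$ in $\mathcal W$ into $O(\delta^{-2})^{\dim\mathcal W}\le\mathrm e^{\eta N}/2$ parts of diameter at most $\delta^2\sqrt N$.

Classify the vectors in $[-L,L]^V$ by the part containing their projection onto $\mathcal W$. On $\mathcal W^\perp$, the matrix $A^j$ has norm at most $\delta^2$. So two vectors in the same class satisfy $\|A^j(\phi-\phi')\|_2=O(\delta^2\sqrt N)$, and hence $\|A^j(\phi-\phi')\|_1=O(\delta^2N)$. Form $\Psi$ by applying $A^j$ to one vector from each class, including $0$. The cells are the intersections of the classes with $\{0,1\}^V$. ∎

For $c\ge0$, a vector $r\in\mathbb R^V$ and a set $F$ of edges, define the nonnegative quantities
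$$\operatorname{im}_c(r)=\max_{\psi\in\Psi}\big(|\langle\psi,r\rangle|-c\,\mathcal E(\psi)\big),\qquad\operatorname{ex}_c(F)=\max_{\psi\in\Psi}\Big(\sum_{e\in F}x_e|\psi(e)|-c\,\mathcal E(\psi)\Big).$$
We call the first the *imbalance* of $r$. Note that $\operatorname{im}_{c+c'}(r+r')\le\operatorname{im}_c(r)+\operatorname{im}_{c'}(r')$ and $\operatorname{im}_0(r)=O(\|r\|_1)$.

### 3.3. Splitting the vertex set into zones

Consider a partition $V=Z_1\cup\dots\cup Z_m$ into *zones*. An edge is *inner* if it lies inside one zone. Put $z_e=m^{k-1}x_e$ for inner edges and $z_e=0$ otherwise. Let $F_0$ be the set of edges with at least two vertices in some zone. Let $\beta_v$ be the $x$-weight of the edges of $F_0$ containing $v$.

**Lemma 3.5.** *The zones can be chosen so that*

- *(Z1) $\|d_z-\mathbf 1\|_2^2=O(\delta N)$;*
- *(Z2) $\sum_v(\beta_v-\varepsilon/2)_+=O(\delta N)$ and $\operatorname{ex}_{\varepsilon/2}(F_0)=O(\eta N)$;*
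- *(Z3) $\operatorname{im}_{\alpha^2}(d_z-\mathbf 1)=O(\eta N)$.*

*Proof.* Assign the vertices to zones independently and uniformly. Then $\mathbb Ez_e=x_e$ and $\mathbb P(e\in F_0)\le k^2/m\le\varepsilon/4$, even conditionally on the zone of one vertex.

Given the zone of $v$, two edges which meet only in $v$ behave independently. The other pairs of edges through $v$ have total weight at most $k\delta$. So $d_z(v)$ and $\beta_v$ have variance $O(\delta)$. This gives (Z1) and the first part of (Z2) in expectation.

The other two bounds hold in expectation by Lemma 3.2 with $\mu=\nu$, taking $a_e=|\psi(e)|$ and $a_e=\psi(e)$ respectively. By Markov's inequality, some partition satisfies all four bounds. ∎

We fix such zones from now on.

## 4. An outline of our method

This section is informal. We take $H$ to be simple and $D$-regular. The nibble stops when the uncovered vertices no longer span enough edges. We avoid this by building two matchings, each of which leaves a constant proportion of the vertices uncovered, and making their vertex sets almost complementary.

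**An almost uniform covered set.** We run a random greedy process on the inner edges and perturb its vertex set by noise of rate $p$. We show that the resulting set has relative entropy $O(\eta N)$ with respect to a binomial set, even for $p=\eta$. The greedy process decreases the entropy at a rate governed by flips of whole edges. Lowering $p$ increases it at a rate governed by flips of single vertices.

The Path lemma bounds the second rate in terms of the first. Flipping all edges of a long path through $v$ flips only $v$ and the leaves of the path. We split the leaves into two halves and hide each half in the noise. This needs $Dp^{(k-2)/2}\gg1$, which explains our exponent.

**Covering the complement.** The complement $T$ of this set is revealed one vertex at a time, separately in each zone. Since the relative entropy is small, the arrival rates are almost uniform. So we can synchronise the zones, and let almost all vertices arrive in groups of $k$ which form edges. This leaves the law within each zone unchanged, so the rest of each zone is still almost covered by some matching. Approximate conservation laws, such as the equality of part sizes in a $k$-partite hypergraph, could obstruct the synchronisation. The test vectors control these.

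**Origins of the ideas.** The entropy calculation follows Yau's relative entropy method [21], in the quantitative form used by Jara and Menezes [7]. Chaining edges into long paths is due to Kothari and Manohar [13] in the setting of codes, and splitting a relation into halves goes back to Kerenidis and de Wolf [10]. Revealing a set through its conditional rates is a discrete form of the Föllmer process (see [11]). The trace bound in Lemma 3.4 is in the spirit of [3]. Waste vertices are used to correct rates in [1] and [8].

**Limitations of the method.** The proof gives no efficient algorithm. It also controls only the total number of uncovered vertices. So we do not obtain the quasirandomness properties in [6, 8], nor a new bound on the chromatic index.

## 5. Finding an almost uniform set which is covered by a matching

**Theorem 5.1.** *There is a random set $T\subseteq V$, whose intersections with the zones are independent, such that the following hold.*

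- *(M1) The expected Hamming distance from $V\setminus T$ to the nearest vertex set of a matching of inner edges is at most $\eta N$.*
- *(M2) The law of $T$ has relative entropy $O(\eta N)$ with respect to $\nu_\alpha$.*
- *(M3) $\mathbb E\operatorname{im}_{3\alpha^2}(T-\alpha\mathbf 1)=O(\eta N)$.*

### 5.1. The greedy process

Put $t_1=1-\alpha$ and $S_0=\emptyset$. At time $t\le t_1$, each edge $e$ disjoint from $S_t$ is added to $S_t$ at rate $z_e(1-t)^{-k}$. Thus $S_t$ is the vertex set of a matching of inner edges, and the zones evolve independently.

For $a>0$ and $b\ge0$ with $a+b\le1/2$, let $Q$ be the following noise. Independently for each coordinate, a $0$ becomes $1$ with probability $a$, and a $1$ becomes $0$ with probability $b$. We write $Q$ for its transition matrix on any number of coordinates.

Let $\Sigma$ be the result of applying $Q$ to $S_t$, and let $\mu$ be its law. Put
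$$\nu=\nu_tQ=\nu_\theta,\qquad\rho=\mu/\nu,\qquad f=\sqrt\rho,\qquad K=\mathrm{KL}(\mu\|\nu),$$
where $\theta=t(1-b)+(1-t)a$. Both measures are strictly positive. For $W\subseteq V$, define
$$\mathcal D(W)=\sum_{\sigma:\,\sigma\cap W=\emptyset}\nu(\sigma)\big(f(\sigma\cup W)-f(\sigma)\big)^2,$$
and put $\mathcal D_V=\sum_v\mathcal D(\{v\})$ and $\mathcal D_E=\sum_ez_e\mathcal D(e)$.

### 5.2. The Path lemma

**Lemma 5.2** (Path lemma). *Let $1/2\le t\le t_1$ and $a=b=p\in[\eta,1/4]$. Then, uniformly in $t$ and $p$,*
$$\mathcal D_V=O(\mathcal D_E+K+\delta N/p).$$

*Proof.* Here $1/2\le\theta\le1-\alpha$. So changing $O(1)$ coordinates of $\sigma$ changes $\nu(\sigma)$ by a bounded factor.

Put $\ell=\lceil1/\gamma\rceil$. A *walk from $v$* is a sequence $P=(e_{-\ell},\dots,e_\ell)$ of edges, each with an ordering of its vertices, such that:

- the first three vertices of $e_0$ are $v$, the first vertex of $e_{-1}$ and the first vertex of $e_1$;
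- for $1\le i<\ell$, the second vertex of $e_{\pm i}$ is the first vertex of $e_{\pm(i+1)}$.

Its weight is $w_P=\prod_i\big(z_{e_i}/(k-1)!\big)$. It is a *path* if there are no other coincidences among its vertices.

The *leaves* of a path are the vertices other than $v$ which lie in only one of its edges. Thus $e_0$ has $k-3$ leaves, $e_{-\ell}$ and $e_\ell$ have $k-1$ each, and all other edges have $k-2$. List the leaves in order from $e_{-\ell}$ to $e_\ell$ and colour them alternately red and blue. Let $R_P$ and $B_P$ be the colour classes.

Since $z\le m^{k-1}x$, summing over one edge at a time gives the following.

- (P1) The walks from $v$ which contain a given $u\ne v$ have total weight $O(\delta)$. So do the walks from $v$ which are not paths.
- (P2) Over all starting vertices, the walks containing a given vertex have total weight $O(1)$. Those containing a given edge $e$ have total weight $O(z_e)$.
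- (P3) If $W_v$ is the total weight of the paths from $v$, then $\sum_v(W_v-1)^2=O(\delta N)$.

To see (P3), build the walks one edge at a time. Each step changes the vector of total weights by $\Gamma(d_z-\mathbf 1)$, for some nonnegative matrix $\Gamma$ with bounded row and column sums. Now use (Z1) and (P1).

**Claim 1.** *Fix a path $P'$ from $v$. Summing over all paths $P$ from $v$ which share another vertex with $P'$, we have*
$$\sum_Pw_P\,p^{-|R_P\cap R_{P'}|}=O(\delta/p).$$
*The same holds for the blue leaves.*

*Proof of Claim 1.* By (P1), the paths with $R_P\cap R_{P'}=\emptyset$ contribute $O(\delta)$. So it suffices to prescribe the vertices at a nonempty set $J$ of leaf positions of one colour, and to show that the paths obeying this prescription have weight $O(p^{|J|}\delta/p)$.

Mark the positions in $J$, and process the edges from the two ends towards $e_0$. Suppose that $e_i$ has $s$ marked positions when we reach it.

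- If $s\le h$, put $c_i=s$.
- If $s>h$, call $e_i$ *full* and put $c_i=\kappa$. If also $i\ne0$, mark its first vertex, as a position in the next edge towards $e_0$.

Put $c=\sum_ic_i$. We show that the weight in question is $O(\delta^c)$, by summing over the edges in the same order. Suppose the vertices at the marked positions of $e_i$ are given. If $e_i$ is not full, then for each choice of its first vertex, sparseness bounds the sum over $e_i$ by $O(\delta^s)$. If $e_i$ is full, then the sum over both $e_i$ and its first vertex is $O(\delta^\kappa)$. In that case the part already summed, as a function of the first vertex, is a combination of point masses with the claimed total mass. So this vertex may be treated as prescribed in the next step.

It remains to compare $c$ with $|J|$. Consider a maximal run of $r$ consecutive full edges, with $e_0$ not among them. It has at most $r(k-2)+1$ leaves, and so at most $r\kappa+1$ positions of $J$. It contributes $r\kappa$ to $c$, and it adds one mark to the adjacent non-full edge towards $e_0$. All remaining positions of $J$ in non-full edges contribute 1 each.

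Now consider a maximal run of $r$ full edges which includes $e_0$. If it contains neither $e_{-\ell}$ nor $e_\ell$, it has $r(k-2)-1$ leaves, and so at most $r\kappa$ positions of $J$. Otherwise $r>\ell$, and it has at most $r\kappa+1$ such positions.

Hence either $c\ge|J|$, or $c\ge\max\{|J|-1,\ell+1\}$. In the first case, $\delta^cp^{-|J|}\le\delta/p$. In the second case, as $\delta/p\le\delta^\gamma$,
$$\delta^cp^{-|J|}\le(\delta/p)^c/p\le(\delta/p)\,\delta^{\gamma\ell}/p\le\delta/p.\qquad∎$$

For a path $P$ from $v$ and a $0/1$ pattern $\omega$ on $V(P)\setminus\{v\}$, let $\chi_{P,\omega}(\sigma)$ be the indicator that $\sigma$ agrees with $\omega$, divided by its $\nu$-probability. Let $\omega_P$ be the pattern which gives the value $i\bmod2$ to each vertex of $e_{\pm i}$ other than its first.

Suppose that $v\notin\tau$ and that $\tau$ agrees with $\omega_P$. Flip the edges in the order $e_0,e_{\pm1},e_{\pm2},\dots$. Each edge is entirely $0$ or entirely $1$ at the moment it is flipped, and the final result is $\tau\oplus\{v\}\oplus R_P\oplus B_P$.

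Put $\chi_P=\chi_{P,\,\omega_P\oplus R_P}$. For $v\notin\sigma$, write $\sigma^v=\sigma\cup\{v\}$ and define
$$\rho_R(\sigma)=\sum_Pw_P\chi_P(\sigma)\rho(\sigma\oplus R_P),\qquad\rho_B(\sigma)=\sum_Pw_P\chi_P(\sigma)\rho(\sigma^v\oplus B_P),$$
where $P$ runs over the paths from $v$. Minkowski's inequality gives
$$\big(\sqrt{\rho_R(\sigma)}-\sqrt{\rho_B(\sigma)}\big)^2\le\sum_Pw_P\chi_P(\sigma)\big(f(\sigma\oplus R_P)-f(\sigma^v\oplus B_P)\big)^2.$$
If $\chi_P(\sigma)\ne0$, the sequence of flips above leads from $\sigma\oplus R_P$ to $\sigma^v\oplus B_P$. Telescoping along it and using (P2), we obtain
$$\sum_v\sum_{\sigma\not\ni v}\nu(\sigma)\big(\sqrt{\rho_R(\sigma)}-\sqrt{\rho_B(\sigma)}\big)^2=O\Big(\sum_v\sum_Pw_P\sum_i\mathcal D(e_i)\Big)=O(\mathcal D_E).\tag{5.1}$$

**Claim 2.** *Both of the sums*
$$\sum_v\sum_{\sigma\not\ni v}\nu(\sigma)\big(\sqrt{\rho_R(\sigma)}-f(\sigma)\big)^2,\qquad\sum_v\sum_{\sigma\not\ni v}\nu(\sigma)\big(\sqrt{\rho_B(\sigma)}-f(\sigma^v)\big)^2$$
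*are $O(K+\delta N/p)$.*

*Proof of Claim 2.* Write $\Sigma=S_t\oplus X$, where $X\sim\nu_p$ is independent of $S_t$. Put $\Lambda_R=\nu_p(X\oplus R)/\nu_p(X)$. This is a product of independent factors indexed by $R$, each with mean 1 and second moment at most $1/p$.

Since $\mu(\sigma\oplus R)=\mu(\sigma)\,\mathbb E[\Lambda_R\mid\Sigma=\sigma]$, we have
$$\rho_R(\sigma)=\rho(\sigma)\,\mathbb E[Y_v\mid\Sigma=\sigma],\qquad\text{where}\quad Y_v=\sum_Pw_P\,\chi_{P,\omega_P}(\Sigma\oplus R_P)\,\Lambda_{R_P}.$$
By Jensen's inequality and $|\sqrt y-1|\le|y-1|$, the first sum is at most $\sum_v\mathbb E(Y_v-1)^2$.

Given $S_t$, the terms of $Y_v$ for two paths which meet only in $v$ are independent. For other pairs $P,P'$, the expected product is $O(w_Pw_{P'}p^{-|R_P\cap R_{P'}|})$. So Claim 1 gives $\operatorname{Var}(Y_v\mid S_t)=O(\delta/p)$.

Substituting $X\oplus R_P$ for $X$ in each term gives
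$$\mathbb E[Y_v\mid S_t]=\mathbb E[\bar Y_v(\Sigma)\mid S_t],\qquad\text{where}\quad\bar Y_v=\sum_Pw_P\chi_{P,\omega_P}.$$
Hence $\mathbb E(Y_v-1)^2\le O(\delta/p)+\mathbb E_\mu(\bar Y_v-1)^2$. By (P1) and (P2), Lemma 3.1 applies to the $\bar Y_v$, and $\mathbb E_\nu\bar Y_v=W_v$. Together with (P3), this bounds the first sum.

The second sum is treated in the same way, with $\sigma^v$, $B_P$ and $\omega_P\oplus R_P\oplus B_P$ in place of $\sigma$, $R_P$ and $\omega_P$. Here we use that $\chi_P(\sigma)=\chi_P(\sigma^v)$ and $\nu(\sigma)=O(\nu(\sigma^v))$. ∎

The lemma follows from (5.1), Claim 2 and the triangle inequality. ∎

### 5.3. The entropy of the process

**Lemma 5.3.** *One can choose $a$ and $b$ as functions of $t$, with $a=b=\eta$ at time $t_1$, so that $K=O(\eta N)$ for all $0\le t\le t_1$.*

*Proof.* Suppose that $\mu$ and $\nu$ depend on a parameter, and that $\mu'=\mu G$ for a matrix $G$ with zero row sums. Differentiating gives $K'=\sum\mu'\log\rho-\sum\nu'\rho$. By the definition of $\Phi$, this is
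$$K'=-\sum_{\sigma\ne\tau}\nu(\sigma)G(\sigma,\tau)\Phi(\rho(\sigma),\rho(\tau))+\sum_\sigma\rho(\sigma)(\nu G-\nu')(\sigma).\tag{5.2}$$

First vary $t$ with $Q$ fixed. Let $\mathcal L_e$ be the generator which fills $e$ at rate 1 when it is empty. Then $G=(1-t)^{-k}\sum_ez_eG_e$, where $G_e=Q^{-1}\mathcal L_eQ$ acts only on the coordinates in $e$. Explicitly, for $W,W'\subseteq e$,
$$G_e(W,W')=Q^{-1}(W,\emptyset)\big(Q(e,W')-Q(\emptyset,W')\big).$$

We first bound the last term of (5.2). For $i,s\in\{0,1\}$, put $g_i(s)=Q(i,s)/\mathbb P_\nu(\sigma_v=s)$. These functions have mean 1 under $\nu$, and
$$\frac{\nu G-\nu'}{\nu}(\sigma)=\sum_ez_e\Big(\prod_{v\in e}g_1(\sigma_v)-\prod_{v\in e}g_0(\sigma_v)\Big)-\sum_v\big(g_1(\sigma_v)-g_0(\sigma_v)\big).$$
Order $V$ and telescope the products. The right-hand side becomes the difference, between $i=1$ and $i=0$, of
$$\sum_v(g_i(\sigma_v)-1)(Y_v^i-1),\qquad\text{where}\quad Y_v^i=\sum_{e\ni v}z_e\prod_{u\in e,\,u<v}g_i(\sigma_u).$$
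Here $\mathbb E_\nu Y_v^i=d_z(v)$, and $g_i(\sigma_v)-1$ is a multiple of $\sigma_v-\theta$. By Lemma 3.1 and (Z1), the last term of (5.2) is therefore $O(K+\delta N)$, provided that $\theta$ is bounded away from 0 and 1.

Let $p_1\le1/4$ be a small positive constant, which will be fixed in Step 2.

**Step 1.** *The interval $0\le t\le1/2$.* We take $b=0$ and $a\le p_1$.

Now $Q^{-1}(W,\emptyset)=0$ unless $W=\emptyset$. So the only off-diagonal entries of $G_e$ which can be negative are $G_e(\emptyset,W)\ge-2^ka^{|W|}$.

Given $\sigma$ disjoint from $e$, add the vertices of $W$ one at a time to obtain $\sigma=\sigma^0,\sigma^1,\dots,\sigma^{|W|}$. Adding a vertex multiplies $\mu$ by at least $a$, and multiplies $\nu$ by $\theta/(1-\theta)\in[a,2]$. Hence $\rho(\sigma^i)\ge a\rho(\sigma^{i-1})/2$ and $a^{|W|}\nu(\sigma)\le a\,\nu(\sigma^{i-1})$. By (3.1),
$$a^{|W|}\nu(\sigma)\Phi(\rho(\sigma),\rho(\sigma\cup W))\le O(a\log(1/a))\sum_i\nu(\sigma^{i-1})\big(f(\sigma^i)-f(\sigma^{i-1})\big)^2.$$
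Summing, the first term of (5.2) is at most $C_0a\log(1/a)\mathcal D_V$, where $C_0$ depends only on $k$ and $m$.

Varying $a$ instead, both $\mu$ and $\nu$ evolve by the generator which adds each absent vertex at rate $1/(1-a)$. So (5.2) and (3.1) give $\partial_aK\le-\mathcal D_V$.

Choose $a(t)=p_1^{\exp(C_0(1/2-t))}$, so that $a'=C_0a\log(1/a)$. The terms involving $\mathcal D_V$ cancel, and $dK/dt\le O(K+\delta N)$. The constant here may depend on $p_1$, since $\theta\ge a(0)$. As $K=0$ at time 0, Grönwall's inequality gives $K=O(\delta N)$ on this interval.

At time $1/2$ we switch to $a=b=p_1$. This amounts to applying further noise, with parameters $p_1^2/(1-p_1)$ and $p_1$, to both measures. So it does not increase $K$.

**Step 2.** *The interval $1/2\le t\le t_1$.* We take $a=b=p$, where $\sqrt p$ decreases linearly from $\sqrt{p_1}$ to $\sqrt\eta$.

Each entry of $G_e$ is within $O(p)$ of the corresponding entry of $\mathcal L_e$. Flipping one coordinate changes $\rho$ by a factor $O(1/p)$. So (3.1) and telescoping over single flips give
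$$\partial_tK\le-\mathcal D_E+O(p\log(1/p))\mathcal D_V+O(K+\delta N).$$
Varying $p$, both measures evolve by the generator which flips each coordinate at rate $1/(1-2p)$. Thus $|\partial_pK|=O(\log(1/p))\mathcal D_V$. The Path lemma now gives
$$\frac{dK}{dt}\le-\mathcal D_E+O\big((p+|p'|)\log(1/p)\big)\Big(\mathcal D_E+K+\frac{\delta N}{p}\Big)+O(K+\delta N),$$
with constants which do not depend on $p_1$.

Since $|p'|\le8\sqrt{p_1p}$, we have $(p+|p'|)\log(1/p)\le9\sqrt{p_1}$. Fix $p_1$ so small that the total coefficient of $\mathcal D_E$ is negative. Also,
$$\int_{1/2}^{t_1}\Big(1+\frac{|p'|}{p}\Big)\log(1/p)\,dt=O(\log^2(1/\delta)).$$
Grönwall's inequality gives $K=O(\delta N\log^2(1/\delta))=O(\eta N)$. ∎

### 5.4. Proof of Theorem 5.1

Let $T=V\setminus\Sigma$ at time $t_1$. Its intersections with the zones are independent, and (M1) holds since $\mathbb E|\Sigma\oplus S_{t_1}|=\eta N$. We have $1-\theta=\alpha+O(\eta)$, so the log-likelihood ratio of $\nu_{1-\theta}$ and $\nu_\alpha$ is $O(\eta N)$. Thus (M2) follows from Lemma 5.3.

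To prove (M3), write $\langle\psi,S_{t_1}-t_1d_z\rangle=\mathcal M_\psi+\mathcal N_\psi$. Here $\mathcal M_\psi$ is the compensated sum of the jumps $\psi(e)$, and
$$\mathcal N_\psi=\int_0^{t_1}\sum_ez_e\psi(e)\Big(\frac{1_{\{e\cap S_t=\emptyset\}}}{(1-t)^k}-1\Big)dt.$$
The jump rates are $O(x_e)$. So Lemma 3.3, with $\lambda$ a small constant, gives
$$\mathbb E\max_{\psi\in\Psi}\big(|\mathcal M_\psi|-\alpha^2\mathcal E(\psi)\big)=O(\eta N).$$

The bracket in $\mathcal N_\psi$ equals $\mathbb E[g_e(\Sigma)\mid S_t]$, where
$$g_e(\sigma)=(1-t)^{-k}Q^{-1}(\sigma\cap e,\emptyset)-1.$$
This function is bounded and has mean zero under $\nu$. Apply Jensen's inequality and Lemmas 3.2 and 5.3 at each time $t$, and integrate. This gives the same bound for $\mathcal N_\psi$.

Together with (Z3), we obtain $\mathbb E\operatorname{im}_{3\alpha^2}(S_{t_1}-t_1\mathbf 1)=O(\eta N)$. Finally, $T-\alpha\mathbf 1=t_1\mathbf 1-\Sigma$, and replacing $S_{t_1}$ by $\Sigma$ costs $O(\eta N)$ in expectation. ∎

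## 6. Using the random set to find a large matching

**Theorem 6.1.** *$H$ has a matching which misses $O(\eta N\log(1/\delta))$ vertices.*

### 6.1. Fractional matchings with prescribed degrees

**Lemma 6.2.** *Let $U\subseteq V$, and let $\pi\in[0,\infty)^V$ vanish on $U$. Let $F$ consist of $F_0$ and all edges meeting $U$. Put*
$$\Delta=\delta N+\sum_{v\notin U}(|\pi_v-1|-\varepsilon)_++\sum_v(\beta_v+(AU)_v-\varepsilon)_++\operatorname{ex}_\varepsilon(F)+\operatorname{im}_\varepsilon(\pi-\mathbf 1).$$
*Then there is a weighting $0\le y\le2x$, vanishing on $F$, such that $d_y\le\pi$ and $\|\pi-d_y\|_1=O(\Delta)$.*

*Proof.* We may ignore the condition $d_y\le\pi$, since decreasing weights to enforce it increases the error by only a constant factor. By the minimax theorem, it then suffices to show that every $\phi\in[-1,1]^{V\setminus U}$ satisfies
$$\langle\phi,\pi\rangle\le2\sum_{e\notin F}x_e\phi(e)_++O(\Delta).\tag{6.1}$$

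By Brouwer's fixed point theorem, we can extend $\phi$ to $V$ so that, with $\psi=(-A)^j\phi$, the value $\phi_v$ is the point of $[-L,L]$ nearest to $\psi_v$ for each $v\in U$. Note that $\psi\in\Psi^*$.

Put $o_v=(\beta_v+(AU)_v-\varepsilon)_+$. As $k^j\varepsilon\le1/2$, we have pointwise
$$|\psi|\le k^j\mathbf 1+LA^jU\le L\mathbf 1+LA^{j-1}o.$$
Hence
$$\sum_{v\in U}|\phi_v-\psi_v|=O(\Delta).\tag{6.2}$$

Put $C_1=k^{j+1}$. By (3.2), $\|\phi-\psi\|_1\le C_1\mathcal E(\phi)$, and so $\mathcal E(\psi)\le2C_1\mathcal E(\phi)$. Approximating $\psi$ by a member of $\Psi$, as in Lemma 3.4, shows that
$$\sum_{e\in F}x_e|\psi(e)|\quad\text{and}\quad|\langle\psi,\pi-\mathbf 1\rangle|$$
are both at most $\varepsilon\mathcal E(\psi)+O(\Delta)$.

We now replace $\psi$ by $\phi$. For $v\notin U$, the edges of $F$ through $v$ have weight at most $\varepsilon+o_v$, and $|\pi_v-1|$ is at most $\varepsilon$ plus a term of $\Delta$. The vertices of $U$ are handled by (6.2). Therefore
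$$\sum_{e\in F}x_e|\phi(e)|\le3C_1\varepsilon\mathcal E(\phi)+O(\Delta),\qquad|\langle\phi,\pi-\mathbf 1\rangle|\le3C_1\varepsilon\mathcal E(\phi)+O(\Delta).$$
Since $\langle\phi,\mathbf 1\rangle=\sum_ex_e\phi(e)$, it follows that
$$\langle\phi,\pi\rangle\le\sum_{e\notin F}x_e\phi(e)+6C_1\varepsilon\mathcal E(\phi)+O(\Delta),$$
while
$$\sum_{e\notin F}x_e|\phi(e)|\ge(1-3C_1\varepsilon)\mathcal E(\phi)-O(\Delta).$$
As $9C_1\varepsilon\le1$ and $\phi(e)+|\phi(e)|=2\phi(e)_+$, this gives (6.1). ∎

### 6.2. Proof of Theorem 6.1

**Step 1.** *Revealing one zone.* Sample $T^*$ as in Theorem 5.1. Given $T^*$, let $T_i$ have the law of $T^*\cap Z_i$ conditioned on the cell which contains $T^*\cap Z_i$. Unconditionally, $T_i$ has the same law as $T^*\cap Z_i$.

Give the vertices of $T_i$ independent uniform arrival times in $[0,1]$, and let $U_i(t)$ be the set of those which have arrived by time $t$. Given $T^*$, this is a Markov chain in which $v\in Z_i\setminus U_i(t)$ arrives at rate
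$$r_v(t)=\frac{\mathbb P(v\in T_i\mid U_i(t),T^*)}{1-t}.$$
Put $r_v(t)=0$ for vertices which have already arrived.

For a binomial subset of $Z_i$ of density $\alpha$, the corresponding rate would be $r^0(t)=\alpha/(1-\alpha t)$. By the standard formula for the relative entropy of jump processes,
$$\mathbb E\int_0^1\sum_{v\in Z_i\setminus U_i(t)}\Phi(r_v(t),r^0(t))\,dt$$
equals the average relative entropy of the conditioned law of $T_i$ with respect to this binomial set. Conditioning adds at most the entropy of the cell. So this quantity is $O(\eta N)$, by (M2) and Lemma 3.4. Since $|r^0/\alpha-1|\le\varepsilon/2$, we deduce from (3.1) that
$$\mathbb E\int_0^1\sum_{v\in Z_i\setminus U_i(t)}\big(|r_v(t)/\alpha-1|-\varepsilon\big)_+\,dt=O(\eta N).\tag{6.3}$$

**Step 2.** *Synchronising the zones.* Given $T^*$, we couple the $m$ chains as follows. At time $t\le1-\eta$, put $U(t)=\bigcup_iU_i(t)$. Apply Lemma 6.2 to $U(t)$ and $\pi=r(t)/\alpha$, choosing $y$ measurably. There are two kinds of jumps:

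- all vertices of an edge $e$ arrive together, at rate $\alpha y_e$;
- a vertex $v$ arrives alone, as *waste*, at rate $q_v(t)=r_v(t)-\alpha d_y(v)$.

After time $1-\eta$ the chains continue independently, and all arrivals count as waste.

Since $y$ vanishes on $F_0$, no jump adds two vertices to one zone. Each vertex $v\in Z_i$ arrives at total rate $r_v(t)$, which depends only on $t$, $U_i(t)$ and $T^*$. So each $U_i$ has exactly the law described in Step 1.

The edges which arrive form a matching $M$ inside $T=\bigcup_iT_i$. With $w(t)=\mathbb E\|q(t)\|_1$, we have
$$\mathbb E|T\setminus V(M)|\le\eta N+\int_0^{1-\eta}w(t)\,dt.\tag{6.4}$$

**Step 3.** *Bounding the waste.* By Lemma 6.2, $w(t)=O(\mathbb E\Delta(t))$. The second term of $\Delta$ is controlled by (6.3).

For the third and fourth terms, we use $U(t)\subseteq T$. By (M2), each $T_i$ has relative entropy $O(\eta N)$ with respect to a binomial subset of $Z_i$ of density $\alpha$. As $k\alpha\le\varepsilon/(4m)$, Lemmas 3.1 and 3.2 respectively give
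$$\mathbb E\sum_v\Big((AT_i)_v-\frac{\varepsilon}{2m}\Big)_+=O(\eta N),$$
$$\mathbb E\max_{\psi\in\Psi}\Big(\sum_ex_e\,|e\cap T_i|\,|\psi(e)|-\frac{\varepsilon}{2m}\mathcal E(\psi)\Big)=O(\eta N).$$
Summing over $i$ and using (Z2), both terms have expectation $O(\eta N)$.

It remains to bound the imbalance. For $\psi\in\Psi$, put $u(t)=\langle\psi,T^*-U(t)\rangle/(1-t)$. Every possible value of $T_i$ lies in the cell of $T^*\cap Z_i$. So Lemma 3.4 and the formula for $r_v$ give
$$\langle\psi,r(t)\rangle=u(t)+O\big(\delta^2N/(1-t)\big).$$
Consider the martingale
$$\mathcal M_\psi(t)=\int_0^t\frac{d\langle\psi,U(s)\rangle-\langle\psi,r(s)\rangle\,ds}{1-s}.$$
Integration by parts gives
$$u(t)=u(0)-\mathcal M_\psi(t)+\int_0^t\frac{u(s)-\langle\psi,r(s)\rangle}{1-s}\,ds.$$
Hence, for $t\le1-\eta$,
$$\langle\psi,r(t)\rangle=\langle\psi,T^*\rangle-\mathcal M_\psi(t)+O(\delta N).\tag{6.5}$$

Let $\xi>0$ be a small constant, and apply Lemma 3.3 with $\lambda=\xi(1-t)$. Since $y\le2x$, the quadratic term in that lemma is
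$$\lambda\int_0^t\frac{\alpha\sum_ey_e\psi(e)^2+\sum_vq_v\psi_v^2}{(1-s)^2}\,ds\le O(\xi)\mathcal E(\psi)+O(\xi)(1-t)\int_0^t\frac{\|q(s)\|_1}{(1-s)^2}\,ds.$$
For small $\xi$, the first term is at most $\alpha^2\mathcal E(\psi)$. Combining this with (6.5) and (M3), we obtain
$$\mathbb E\operatorname{im}_{4\alpha^2}(r(t)-\alpha\mathbf 1)=O\Big(\frac{\eta N}{\xi(1-t)}+\xi(1-t)\int_0^t\frac{w(s)}{(1-s)^2}\,ds\Big),$$
with a constant independent of $\xi$. As $4\alpha\le\varepsilon$, the same bound holds for $\mathbb E\operatorname{im}_\varepsilon(\pi-\mathbf 1)$.

Now integrate all these bounds over $0\le t\le1-\eta$. Since $\int_s^1(1-t)\,dt=(1-s)^2/2$, we get
$$\int_0^{1-\eta}w\le O(\xi)\int_0^{1-\eta}w+O\big(\xi^{-1}\eta N\log(1/\eta)\big).$$
The integral is finite, so for small $\xi$ the first term can be absorbed. By (6.4),
$$\mathbb E|T\setminus V(M)|=O(\eta N\log(1/\delta)).$$

**Step 4.** *Completing the matching.* For each $i$, choose a matching $M_i$ of $H[Z_i]$ which minimises $s_i=|V(M_i)\oplus(Z_i\setminus T_i)|$. This number depends only on $T_i$, whose law is unchanged. So (M1) gives $\sum_i\mathbb Es_i\le\eta N$.

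Delete from each $M_i$ the edges which meet $T_i$, and add the remaining edges to $M$. The result is a matching which misses at most $|T\setminus V(M)|+k\sum_is_i$ vertices. In expectation, this is $O(\eta N\log(1/\delta))$. ∎

## 7. Proofs of the main results and corollaries

*Proof of Theorem 1.4.* We may assume that $x\ne0$. Multiply $x$ by a factor in $[1-\delta,1)$ so that $s=\sum_v(1-d_x(v))$ is a positive rational number. This loses at most $\delta N$ from $k\sum_ex_e$.

Take $q$ disjoint copies of $H$, where $qs$ is a very large integer, and add $(k-1)qs$ new vertices. For each old vertex $v$, spread weight $1-d_x(v)$ evenly over all sets consisting of $v$ and $k-1$ new vertices. The result is a perfect fractional matching on at most $kqN$ vertices. It is $(h,\delta)$-sparse if $q$ is large enough.

Apply Theorem 6.1 with $\gamma/2$ in place of $\gamma$. The resulting matching misses at most $\delta^{1-\gamma}qN/2$ vertices, and it has at most $qs$ new edges. So in some copy of $H$ its old edges cover at least $N-s-\delta^{1-\gamma}N/2$ vertices. This suffices. ∎

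*Proof of Theorem 1.3.* We may assume that $\gamma<1$. Give each edge weight $1/D$, adding the weights of parallel edges. Apply Theorem 1.4 with $h=1$ and $\delta=(C/D)^{1/\kappa}$, and note that $1/\kappa=\min\{1,2/(k-2)\}$. ∎

*Proof of Corollary 1.5.* The uniform perfect fractional matching satisfies $d_x(S)=O(n^{1-|S|})$ for $|S|\le t$. So Theorem 1.4 applies with $h=t-1$ and $\delta=O(n^{-(t-1)/\kappa})$. ∎

*Proof of Corollary 1.6.* We use a standard auxiliary hypergraph, as in [8]. Its vertex set is $E(H)\cup(V\times[D])$, and its edges are the sets $\{e\}\cup(e\times\{i\})$ with $e\in E(H)$ and $i\in[D]$. It is $(k+1)$-uniform and $D$-regular, has codegree at most $C$, and has $(k+1)|E(H)|$ vertices. Its matchings are the proper partial $D$-colourings of $E(H)$. Now apply Theorem 1.3 with $\gamma/2$ in place of $\gamma$. ∎

## 8. Matchings and locally correctable codes

It is natural to hope that the exponent $1$ is correct for every $k$. We have neither proved nor disproved this for $k\ge5$. The next result shows what an improvement in the fractional setting would imply.

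**Proposition 8.1.** *Let $k\ge3$ and $0<a\le1$. Suppose that, whenever a $k$-uniform hypergraph on $N$ vertices has a fractional matching $x$ with $d_x(uv)\le\delta$ for all pairs, it has a matching covering $k\sum_ex_e-\delta^{a-o(1)}N$ vertices. Then for every Steiner system $S(2,k,n)$, the space of binary vectors orthogonal to all blocks has dimension at most $n^{1-a+o(1)}$.*

*Proof.* Put $D=(n-1)/(k-1)$, and let $r\in\{0,1\}^V$ be nonzero. Choose $c\in[0,1)$ so that $q=c+|r|/D$ is an integer. Then $1\le q\le k$.

The weights $y_e=(c+r(e))/D$ satisfy $d_y(v)=q+r_v-r_v/D$. Replace each point $v$ by $q+r_v$ copies, and spread each $y_e$ evenly over the copies of $e$. This gives a fractional matching on $O(n)$ vertices, with pair degrees $O(1/n)$ and total deficiency $|r|/D\le k$.

By assumption, some matching misses at most $n^{1-a+o(1)}$ of these vertices. Reducing modulo 2 shows that $r$ is within Hamming distance $n^{1-a+o(1)}$ of the span of the blocks and $\mathbf 1$. This holds for every $r$. Counting the vectors in a Hamming ball, this span has codimension at most $n^{1-a+o(1)}$. ∎

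The space in Proposition 8.1 is a binary linear locally correctable code with $k-1$ queries. For such codes, Kothari and Manohar [13] conjectured the dimension bound $n^{1-2/(k-2)+o(1)}$. Alrabiah and Guruswami [2] proved it for even $k\ge6$; see Lin [15] for recent work on odd $k$. This is exactly the bound given by our exponent $a=2/(k-2)$. Any larger exponent for some $k\ge5$ would give a polynomially stronger bound for the codes of Steiner systems, and we are not aware of such a result.

## References

1. N. Alon, J.-H. Kim and J. Spencer, Nearly perfect matchings in regular simple hypergraphs, *Israel J. Math.* 100 (1997), 171–187.
2. O. Alrabiah and V. Guruswami, Near-tight bounds for 3-query locally correctable binary linear codes via rainbow cycles, arXiv:2404.05864.
3. B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff, Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes, arXiv:1009.4375.
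4. H. Finner, A generalization of Hölder's inequality and some probability inequalities, *Ann. Probab.* 20 (1992), 1893–1901.
5. P. Frankl and V. Rödl, Near perfect coverings in graphs and hypergraphs, *European J. Combin.* 6 (1985), 317–326.
6. S. Gould and T. Kelly, Advancing the Rödl nibble: new bounds on matchings and the list chromatic index of hypergraphs, arXiv:2511.11375.
7. M. Jara and O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.
8. D. Y. Kang, D. Kühn, A. Methuku and D. Osthus, New bounds on the size of nearly perfect matchings in almost regular hypergraphs, arXiv:2010.04183.
9. P. Keevash, A. Pokrovskiy, B. Sudakov and L. Yepremyan, New bounds for Ryser's conjecture and related problems, arXiv:2005.00526.
10. I. Kerenidis and R. de Wolf, Exponential lower bound for 2-query locally decodable codes via a quantum argument, *J. Comput. System Sci.* 69 (2004), 395–420.
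11. B. Klartag and J. Lehec, Poisson processes and a log-concave Bernstein theorem, *Studia Math.* 247 (2019), 85–107.
12. A. Kostochka and V. Rödl, Partial Steiner systems and matchings in hypergraphs, *Random Structures Algorithms* 13 (1998), 335–347.
13. P. K. Kothari and P. Manohar, An exponential lower bound for linear 3-query locally correctable codes, arXiv:2311.00558.
14. H. Lee, Matching statistics in regular hypergraphs and applications, arXiv:2611.17197.
15. A. D. Lin, A short proof and generalization of the rainbow cycle theorem and improved bounds for binary even-query LCCs, arXiv:2611.05034.
16. R. Montgomery, A proof of the Ryser–Brualdi–Stein conjecture for large even $n$, arXiv:2310.19779.
17. N. Pippenger and J. Spencer, Asymptotic behavior of the chromatic index for hypergraphs, *J. Combin. Theory Ser. A* 51 (1989), 24–42.
18. V. Rödl, On a packing and covering problem, *European J. Combin.* 6 (1985), 69–78.
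19. V. H. Vu, New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help, *Random Structures Algorithms* 17 (2000), 29–63.
20. R. M. Wilson, An existence theory for pairwise balanced designs III, *J. Combin. Theory Ser. A* 18 (1975), 71–79.
21. H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg–Landau models, *Lett. Math. Phys.* 22 (1991), 63–80.
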